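\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
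\newcommand{\cZ}{\mathcal Z}
\newcommand{\tX}{\widetilde{\mathcal X}}
\newcommand{\brho}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Lo}{\otimes^{\mathbf L}}

\begin{document}

\title[Mod $p$ representations of $\GL_2$ without genericity]
{The mod $p$ representations of $\GL_2$ in the cohomology of Shimura curves, without genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an extension of $\Q_p$ of degree $d$, with $2\le d<p$. We describe the subrepresentations of the $\GL_2(L)$-representations in the mod $p$ cohomology of Shimura curves, for an arbitrary local Galois representation. Up to finite-dimensional pieces, they correspond to the subrepresentations of its $d$-th tensor power under a wreath product. In the non-generic cases the length is not $d+1$: the values $\lfloor(d+2)^2/4\rfloor$, $d+1+2^{d-1}$ and $d+1+2^d$ appear. The main tool is the Igusa stack.
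\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, $L$ an extension of $\Q_p$ of degree $d$, and $G=\GL_2(L)$. An irreducible admissible representation of $G$ over $k=\overline{\F}_p$ is a character, a principal series, a special series or supersingular \cite{BL}. For $d\ge2$ the last class has not been classified, and one studies instead the representations provided by Shimura curves.

We use the setting of \cite{Hu}. Let $D$ be a quaternion algebra over a totally real field $F$, split at exactly one infinite place. Let $X_U$ be the associated Shimura curves, and $S^D(k)=\varinjlim_UH^1_{\text{\'et}}(X_{U,\overline F},k)$. Let $\brho:G_F\to\GL_2(k)$ be continuous and irreducible, with
\[\pi^D(\brho):=\Hom_{G_F}(\brho,S^D(k))\ne0.\]
Fix a place $v|p$ at which $D$ splits. Put $L=F_v$ and $\brho_v=\brho|_{G_L}$, and write $\omega$ for the mod $p$ cyclotomic character.

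Suppose for a moment that $L$ is unramified and that $\brho_v$ is a generic non-split extension of $\chi_2$ by $\chi_1$. Following \cite{BP}, the local factor at $v$ conjectured in \cite{BDJ} should be uniserial with constituents $\pi_0,\dots,\pi_d$, the two outer ones being principal series and the others supersingular. Hu \cite[Thm.~1.1]{Hu} assumed that the local factor exists and showed that it has a unique subrepresentation of length two which is an extension of a supersingular representation by a principal series. Under stronger genericity and multiplicity one hypotheses, the expected shape was proved for $d=2$ in \cite{HW}, and uniseriality with length at most $d+1$ in \cite{B2}. See \cite{Be} for higher multiplicity. For arbitrary $L$ and $\brho_v$, the length is now known to be finite \cite{So,Zh,DLLM}. None of these works describes the constituents when $\chi_1\chi_2^{-1}$ is $1$ or $\omega^{\pm1}$.

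From now on we assume only that
\[2\le d<p.\]
The group $\cG=G_L^d\rtimes S_d$ acts on $\brho_v^{\otimes d}$. Call a subrepresentation $\pi'\subset\pi$ \emph{saturated} if $\pi/\pi'$ has no non-zero finite-dimensional subrepresentation. Our main theorem is the following.

\begin{theorem}\label{thm-lattice}
Let $U^v$ be a sufficiently small level away from $v$, and $\pi=\pi^D(\brho)^{U^v}$. For some integer $m$, the lattice of saturated subrepresentations of $\pi$ is isomorphic to the lattice of $\cG$-submodules of $(\brho_v^{\otimes d})^{\oplus m}$.

Two infinite-dimensional constituents of $\pi$ are isomorphic if and only if the corresponding simple $\cG$-modules are. Such a constituent is non-supersingular if and only if its $\cG$-module is a character trivial on $S_d$.
\end{theorem}

We also determine the one-dimensional constituents. There can be exponentially many.

\begin{theorem}\label{thm-char}
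Exclude the case where $L\cong\Q_p(\mu_p)$ and $\brho_v^{\rm ss}$ is scalar. Then $\pi^D(\brho)|_G$ is a direct sum of copies of one representation $\pi_v$, for which Theorem \ref{thm-lattice} holds with $m=1$, and which has no non-zero finite-dimensional subrepresentation. The one-dimensional constituents of $\pi_v$ are indexed by the characters $\chi$ with $\brho_v^{\rm ss}\cong\chi\oplus\chi\omega$. The one indexed by $\chi$ has multiplicity $2^d$ if $\chi$ embeds in $\brho_v$, and $2^{d-1}$ otherwise.
\end{theorem}

This tells us when the conclusion of Hu's theorem holds.

\begin{corollary}\label{cor-main}
In Theorem \ref{thm-char}, let $\brho_v$ be a non-split extension of $\chi_2$ by $\chi_1$. Then $\pi_v$ contains an extension of an irreducible supersingular representation by an irreducible principal series if and only if $\chi_1\chi_2^{-1}\neq\omega$, and this subrepresentation is then unique. If $\omega^2\ne1$, the numbers of constituents of $\pi_v$ are as follows.
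\[
\begin{array}{c|cccc}
\chi_1\chi_2^{-1}&\text{principal}&\text{special}&\text{supersingular}&\text{characters}\\ \hline
\ne1,\omega^{\pm1}&2&0&d-1&0\\
1&d+1&0&\lfloor d^2/4\rfloor&0\\
\omega&1&1&d-1&2^{d-1}\\
\omega^{-1}&1&1&d-1&2^{d}
\end{array}
\]
In the first row $\pi_v$ is uniserial.
\end{corollary}

For scalar $\brho_v$ and $L\not\cong\Q_p(\mu_p)$, the two theorems and Schur--Weyl duality give $\pi_v\cong\bigoplus_{0\le j\le d/2}\sigma_j^{\oplus(d-2j+1)}$. Here $\sigma_0$ is a principal series and the other $\sigma_j$ are distinct supersingular representations. We do not treat $p\le d$, nor the one-dimensional constituents in the case excluded from Theorem \ref{thm-char}.

The proof gives a Kirillov model for the whole localized cohomology (Theorem \ref{thm-model}). Characters of the unipotent group define divisors of degree $d$ on the Fargues--Fontaine curve, and the Igusa stack \cite{DHKZ} allows us to exchange a point of such a divisor with the point over which the Shimura curve is defined. When $\brho_v$ has non-scalar endomorphisms, this has to be combined with a depth estimate over the Hecke algebra. The one-dimensional constituents are then counted by Galois cohomology.

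Several ideas come from earlier work. The symmetric power sheaves are those of Drinfeld \cite{Dr}; see \cite{Fa,AL} for their use on the Fargues--Fontaine curve with $\ell$-adic coefficients. The model for $L=\Q_p$ is due to Colmez \cite{Co}. For $L$ unramified and $\brho_v$ generic semisimple, \cite{B1} recovers the tensor power of $\brho_v$ from $\pi$ on an open subset of our space $\cZ$. A candidate for the Kirillov model is proposed in \cite{B3} for $L$ unramified quadratic. Our use of Cartier duality on the ordinary locus follows \cite{Ho}. Proposition \ref{prop-exchange}(ii) takes the place of the theorem of Emerton used in \cite{Hu}.

Section \ref{sec-prep} fixes the tools. Section \ref{sec-local} attaches representations of the mirabolic group to $\cG$-modules and finds their subrepresentations. Section \ref{sec-global} proves the theorems. Four analytic lemmas are kept for the appendix.

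\section{Preparation}\label{sec-prep}

Let $\varpi$ be a uniformizer of $L$ and $q$ the order of its residue field. Let $P\subset G$ be the upper triangular subgroup, $N\cong L$ its unipotent radical, and $N_n=p^{-n}\cO_L$. We embed $L^\times$ in $G$ by $a\mapsto\mathrm{diag}(1,a)$ and put $P_1=N\rtimes L^\times$. Let $W$ be the Weil group of $L$. Characters of $W$ and of $L^\times$ are identified by the Artin map sending uniformizers to \emph{arithmetic} Frobenius elements. A $\cG$-module is a discrete $k$-vector space with a continuous action of $\cG$.

\subsection{Restriction to $P$}
The ring $R=\varinjlim_nk[[N_n]]$ is the perfection of $k[[N_0]]=k[[Y_1,\dots,Y_d]]$ and has weak dimension $d$. Smooth representations of $N$ are the $(Y)$-power torsion $R$-modules. Poincar\'e duality for the $N_n$ gives
\begin{equation}\label{eq-PD}
\Tor^R_{d-i}(\kappa,k)=\omega\otimes\varinjlim_{\rm cores}H^i(N_n,\kappa).
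\end{equation}
The maximal ideal of $R$ is idempotent, so the \emph{$N$-trivial} representations, those on which $N$ acts trivially, form a Serre class. We write $\approx$ for an isomorphism modulo this class. The \emph{saturation} of $\kappa'\subset\kappa$ is the preimage of $(\kappa/\kappa')^N$. In a smooth representation of $G$, a vector fixed by $N$ is fixed by $\SL_2(L)$. So this agrees with the introduction for admissible representations of finite length.

We use the following results of Pa\v{s}k\=unas \cite[Thm.~1.1 and \S5]{Pa}. Special series and supersingular representations stay irreducible on $P$. Each $\Ind_P^G\chi$ has an irreducible $P$-subrepresentation $\kappa_\chi$ of codimension one, which is a twist of $C_c^\infty(N)$; special series restrict to such representations. A $P$-map from $\kappa_\chi$ to a smooth representation of $G$ extends to a $G$-map on $\Ind_P^G\chi$. A $P$-map from a supersingular representation to a smooth representation of $G$ is a $G$-map.

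\begin{lemma}\label{lem-PG}
Let $\tau$ be a union of admissible $G$-representations of finite length. Every saturated $P$-subrepresentation of $\tau$ is $G$-stable.
\end{lemma}
\begin{proof}
It suffices to show that $G\kappa/\kappa$ is $N$-trivial for every $P$-subrepresentation $\kappa$, when $\tau$ has finite length. For irreducible $\kappa$ this follows from the facts above. In general, take an irreducible $\kappa_1\subset\kappa$ and apply induction to $\tau/G\kappa_1$.
\end{proof}

\subsection{The sheaf $\cQ$}
We use the language of \cite{Sc2}. The letter $C$ denotes a complete algebraically closed valued field of characteristic $p$, and geometric points have rank one. For an affinoid perfectoid $S=\Spa(A,A^+)$ of characteristic $p$, put $\cQ(S)=A/A^{\circ\circ}$. This v-sheaf is acyclic on affinoid perfectoids, and its cohomology commutes with cofiltered limits of qcqs spaces. If $X$ is qcqs over $C$, then $H^i(X\times_CS,\cQ)=H^i(X,\cQ)\otimes_{\cO_C}A^\circ$. Since $\cQ=\cO^{\circ\circ}\otimes\cQ$ and $\cO^{\circ\circ}$ is flat, almost isomorphisms between the $A^\circ$-modules built from $\cQ$ below are isomorphisms. We put $\RG_c(X,\cF)=\varinjlim\RG(X,j_!j^*\cF)$, where $j$ runs over the inclusions of quasi-compact opens.

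Let $B=k[[s_1^{1/p^\infty},\dots,s_n^{1/p^\infty}]]$ and $g=s_1\cdots s_n$, and let $J$ be the flat ideal $(g^{1/p^\infty})$. Let $X_B$ be the analytic locus of $\Spa B$, and $X_B^*=\{g\ne0\}$. Let $\cC=H^n_{(s)}(B)$ and $\cS=J\otimes_B\cC$. These have as bases the monomials $s^{-\alpha}$ with all $\alpha_i>0$, respectively all $\alpha_i\geq0$.

Cover $X_B$ by the $n$ affinoids on which one $|s_j|$ is maximal. On the intersection indexed by $I$, the sections of $\cQ$ have as basis the $s^\alpha$ with $\sum\alpha_i\le0$ and $\alpha_i\ge0$ for $i\notin I$. The \v{C}ech computation for projective space gives an exact triangle, and tensoring it with $J$ gives an equality:
\begin{equation}\label{eq-cech}
k\to\RG(X_B,\cQ)\to\cC[1-n],\qquad \RG_c(X_B^*,\cQ)=\cS[1-n].
\end{equation}

\subsection{Divisors}
We recall some facts from \cite{Fa} and \cite[Ch.~II]{FS}. Let $\Div^n$ be the space over $k$ of effective divisors of degree $n$ on the Fargues--Fontaine curve of $L$. The map $\mathrm{add}:(\Div^1)^n\to\Div^n$ is proper, surjective and quasi-pro-\'etale, and its geometric fibres are the $S_n$-orbits. If $C_0$ is the tilt of the completion of $\overline L$, then $\tX=\Spa C_0$ is a $W$-torsor over $\Div^1$. It carries a section $t$ of $\cO(1)$ that cuts out the universal divisor. We also write $t$ for its Lubin--Tate coordinate.

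Let $\Omega\cong\cO(d)$ be the pullback of $\cO(1)$ from the curve of $\Q_p$. Through the trace, its sections over $S$ are the continuous characters $\psi:N\to1+A^{\circ\circ}$. Hence the analytic locus $\cZ$ of $\Spa\widehat R$ is an $L^\times$-torsor over $\Div^d$. The product $t_1\cdots t_d$ defines a map $\tX^d\to\cZ$.

A $\cG$-module $V$ gives an equivariant local system on $(\Div^1)^d$, and we put
\[\cV=(\mathrm{add}_*V)^{S_d}.\]
We view $\cV$ as an $L^\times$-equivariant sheaf on $\cZ$. It is exact in $V$ because $p>d$. For $V=\chi^{\otimes d}$ it is constant, with $L^\times$ acting by $\chi$.

Let $\cZ^{(r)}\subset\cZ$ be the closed locus of divisors with at most $d-r$ distinct points.

\begin{lemma}\label{lem-dim}
Let $\cF=\cO^{\circ\circ}\otimes\cF$ be an \'etale sheaf of $\cO^\circ$-modules on $\cZ$, supported on $\cZ^{(r)}$. Then $H^i(\cZ,\cF)=0$ for $i>d-1-r$.
\end{lemma}
\begin{proof}
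By almost purity, \'etale and analytic cohomology of $\cF$ agree. The set $\cZ^{(r)}$ is covered by images, under generalizing maps, of spaces $X_B^*$ in $d-r$ variables. So it has Krull dimension at most $d-1-r$. The Krull dimension of a spectral space bounds its cohomological dimension \cite{Sch}.
\end{proof}

For a smooth representation $\kappa$ of $P_1$, put $\cJ(\kappa)=\Tor_d^R(\kappa,\cQ)$, an equivariant sheaf on $\cZ$. Tensoring \eqref{eq-cech} with $\kappa$ gives an exact triangle
\begin{equation}\label{eq-inv}
\kappa\Lo_Rk\to\RG(\cZ,\kappa\Lo_R\cQ)\to\kappa[1],
\end{equation}
and so a natural map $\varepsilon:H^{d-1}(\cZ,\cJ(\kappa))\to\kappa$. If $\kappa\Lo_R\cQ$ lies in degree $-d$, then $\varepsilon$ is $\approx$. If $\kappa$ is injective for every $N_n$, then $\varepsilon$ is bijective and $H^0(\cZ,\cJ(\kappa))=\Tor_d^R(\kappa,k)$.

\section{Local results}\label{sec-local}

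For a $\cG$-module $V$ define
\[R\cK(V)=\RG(\cZ,\cV\otimes\cQ)[d-1],\qquad\cK(V)=H^0(R\cK(V)).\]
Then $\cK(V)$ is a smooth representation of $P_1$. The functor $\cK$ commutes with filtered colimits, and it is right exact by Lemma \ref{lem-dim}. The same lemma and the surjectivity of $(Y_j):\cQ^d\to\cQ$ show that $\cK(V)$ has no non-zero $N$-trivial quotient. By \eqref{eq-PD} we have $\cJ(C_c^\infty(N))=\omega\otimes\cQ$. Hence
\begin{equation}\label{eq-PS}
\cK((\chi\omega)^{\otimes d})\cong C_c^\infty(N)\otimes\chi .
\end{equation}

\begin{theorem}\label{thm-local}
(i) The representations $H^j(R\cK(V))$ for $j<0$, and $\cK(V)^N$, are $N$-trivial and locally finite under $L^\times$. In particular $\cK$ is exact up to $\approx$.

(ii) Let $V$ be finite-dimensional. Sending $V'$ to the saturation of the image of $\cK(V')$ is a bijection from submodules of $V$ to saturated $P_1$-subrepresentations of $\cK(V)$.
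\end{theorem}

It follows that $\cK(V)\not\approx0$ for every $V\neq0$. By considering graphs, it also follows that non-isomorphic simple modules give non-isomorphic simple objects modulo $\approx$.

\subsection{Base change}
For the proof we may assume that $V$ is finite-dimensional. Choose a finite Galois extension $L'/L$ such that $G_{L'}^d$ acts trivially on $V$. Let $W'$ be the image of $W$ in $L^\times\times\mathrm{Gal}(L'/L)$, and $\cX\to\Div^1$ the corresponding $W'$-torsor. By the theory of the field of norms, $\cX=\Spa k((s^{1/p^\infty}))$. We can choose $s$ so that some central $\gamma\in W'$, trivial on $L'$, raises $s$ to a power $q^a>1$.

Take $n=d$ in \eqref{eq-cech}, so that $\cX^d=X_B^*$. The product map $\nu:\cX^d\to\cZ$ comes from a map $R\to B$, and the $Y_j$ vanish where $g$ does. On $\cX^d$ the ratio
\begin{equation}\label{eq-size}
\min_j\mathrm{val}(Y_j)\Big/\prod_i\mathrm{val}(s_i)^{1/d}
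\end{equation}
is bounded above and away from zero. Indeed it is continuous and positive. It is invariant under $\gamma^d$ in each factor, as $\varpi^d/q$ is a unit, and the quotient by these elements is quasi-compact.

So each locus $\{\mathrm{val}(g)\le c\min_j\mathrm{val}(Y_j)\}$ lies in a quasi-compact subset of $\cX^d$. Multiplication therefore defines a map $J\otimes_R(\cV\otimes\cQ)\to\nu_!(\nu^*\cV\otimes\cQ)$.

\begin{lemma}\label{lem-bc}
(a) $\cQ\Lo_RR\cK(V)\cong\cV\otimes\cQ[d]$.

(b) $J\Lo_RR\cK(V)\cong\RG_c(\cX^d,\nu^*\cV\otimes\cQ)[d-1]$.

(c) For a smooth representation $\kappa$ of $N$, the complex $J\Lo_R\kappa$ lies in degree $0$. It vanishes if $\kappa$ is $N$-trivial.
\end{lemma}
\begin{proof}
The functor $\RG(\cZ,-)$ commutes with $\Lo_R$. So (a) and (b) reduce to statements about the stalk at a geometric point $z'=\Spa C'$, where we may take $V$ trivial. We use that perfect algebras over a perfect ring are Tor-independent \cite[Lem.~3.16]{BS}.

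(a) Let $z=\Spa C$ be another geometric point. The completed generic fibre of $\cO_C\otimes_R\cO_{C'}$ is the ring of functions on $z\times_\cZ z'$. Thus $\cO_C\Lo_R(\cV\otimes\cQ)=Rz_*(z^*\cV\otimes\cQ)$. Take global sections. Replacing $\cO_C$ by $\cQ(C)$ shifts the result by one.

(b) Let $A$ be the completed generic fibre of $B\otimes_R\cO_{C'}$. Tor-independence for $B$ and $B/J$ identifies $J\Lo_R\cQ(C')$ with $\RG_c(\{g\ne0\},\cQ)$, computed in $\Spa A$. We must show that this open set is $\nu^{-1}(z')$, that is, that the $s_i$ are topologically nilpotent on it. By \eqref{eq-size} and the inequality of arithmetic and geometric means, for each $n$ there is an $r$ with $|s_i^rg|\le\max_j|Y_j^n|$ on $X_B$. Lemma \ref{lem-corona} gives $(s_i^rg)^{4d+4}\in(Y_1^n,\dots,Y_d^n)$. Letting $n$ grow, we get $|s_i|<1$ at each rank one point with $g\ne0$.

(c) By Lemma \ref{lem-corona}, $g$ lies in the radical of $(Y)B$. So $B\otimes_Rk=(B/J)\otimes_Rk$ and $J\Lo_Rk=0$. Now (b) for $V=k$ and \eqref{eq-cech} give $J\Lo_RH^d_{(Y)}(R)=\cS$. Hence $J\Lo_R\kappa=\cS\Lo_R\kappa[-d]$. The left side lies in degrees $\le0$ and the right side in degrees $\ge0$.
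\end{proof}

Composing (b) with $\nu^*\cV\hookrightarrow V$, we obtain a $B$-linear map
\[\mu:J\otimes_R\cK(V)\to V\otimes\cS,\]
equivariant for $W'^d\rtimes S_d$.

\subsection{Subrepresentations}
\begin{proof}[Proof of Theorem \ref{thm-local}]
(i) Let $\Delta$ be the kernel of the product map $W'^d\to L^\times$. Let $\Gamma\cong\Z^{d-1}$ be its central cocompact subgroup $\{(\gamma^{n_i}):\sum n_i=0\}$. We have $\cX^d/\Delta=\cZ\times_{\Div^d}(\Div^1)^d$. The group $\Gamma$ acts properly discontinuously on $\cX^d$ with quasi-compact quotient, so
\[\RG(\cX^d/\Gamma,\cQ)=\RG_c(\cX^d,\cQ)\Lo_{k[\Gamma]}k=\RG(\Gamma,\cS).\]
The sign characters of $S_d$ on $H_c^{d-1}$ and on $\wedge^{d-1}\Gamma$ cancel. Therefore
\begin{equation}\label{eq-formula}
R\cK(V)=\RG(\Delta,V\otimes\cS)^{S_d}[d-1].
\end{equation}
The kernel of $\cS\to\cC$ is filtered by tensor products in which some factor, say the $i$th, is $k$. On such a piece $N$ acts trivially. So does the central subgroup of the $i$th copy of $W'$ that fixes $L'$, whose image in $L^\times$ has finite index. These pieces thus contribute only $N$-trivial, locally finite cohomology to \eqref{eq-formula}.

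On the other hand $\cC$ is free over $k[\Gamma]$, so it contributes only in degrees $\ge0$. This proves the assertion for $H^j$, $j<0$, and for the kernel of $\cK(V)\to V\otimes\cC_\Gamma$.

If $c\in\cK(V)$ maps to the class of $c_0$ in $V\otimes\cS_\Gamma$, then $\mu(b\otimes c)=\sum_{\delta\in\Gamma}b\cdot\delta c_0$ for $b\in J$. The group $\Gamma$ permutes the monomials of $\cC$ freely, and a given monomial survives multiplication by $g^\epsilon$ for small $\epsilon$. So $\mu(J\otimes c)=0$ forces $c$ to vanish in $V\otimes\cC_\Gamma$. With Lemma \ref{lem-bc}(c), this completes (i) and gives
\begin{equation}\label{eq-ker}
\cK(V)^N=\{c:\mu(J\otimes c)=0\}.
\end{equation}

(ii) Let $\kappa\subset\cK(V)$ be a $P_1$-subrepresentation and $\cS'=\mu(J\otimes\kappa)$. We claim that $\cS'=V(\kappa)\otimes\cS$ for a submodule $V(\kappa)\subset V$. Divide by the largest $V'\otimes\cS$ contained in $\cS'$, and suppose that what remains is non-zero. As $\cS'=J\cS'$, some element involves a monomial $s^{-\alpha}$ with all $\alpha_i>0$. Take $\alpha$ maximal and multiply by $s^\alpha g^{-\epsilon}$ for small $\epsilon$. This gives $u\otimes g^{-\epsilon}\in\cS'$ with $u\ne0$. Applying powers of $(\gamma,\dots,\gamma)$, we get $u\otimes\cS\subset\cS'$, a contradiction.

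Call a $B$-module \emph{negligible} if, for each geometric point $z\in\cX^d$ not above $\cZ^{(1)}$, each of its elements is killed by elements $b\in B$ with $\mathrm{val}(b(z))$ arbitrarily small. Such modules form a Serre class, and $-\Lo_B\cQ(z)$ kills them. In particular $\cS$ is not negligible.

The kernel and cokernel of $\mu$ are negligible. Indeed they are subquotients of $H^*_c(\cX^d,(V/\nu^*\cV)\otimes\cQ)$. A class in this group is killed by every $b$ with $|b|\le|g^r|$ on a certain quasi-compact part of the locus $\bigcup_{i\ne j}\{t_i\in L^\times t_j\}$, for a certain $r$. Take for $b$ a product of finitely many elements $P_n(t_i,[\varpi^a]t_j)^{\epsilon/q^n}$ from Lemma \ref{lem-cap}. For large $n$ it satisfies the inequality. Its valuation at $z$ is $O(\epsilon)$, uniformly in $n$.

It follows that $\mu$ is surjective, so $V(\kappa)=V'$ when $\kappa$ is the image of $\cK(V')$. Conversely, let $V'=V(\kappa)$. By \eqref{eq-ker} for $V/V'$, we have $\kappa\subset\cK(V')$ up to $\approx$. So we may assume $V'=V$. Put $\kappa''=\cK(V)/\kappa$. Then $J\otimes\kappa''$ is a quotient of $\ker\mu$, so $\cJ(\kappa'')$ is supported on $\cZ^{(1)}$. By Lemma \ref{lem-dim}, $H^{d-1}(\cZ,\cJ(\kappa''))=0$. By (i) and Lemma \ref{lem-bc}(a), the map $\varepsilon$ for $\cK(V)$ is $\approx$. Naturality of $\varepsilon$ now shows that $\kappa''$ is $N$-trivial.
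\end{proof}

\subsection{The $N$-trivial terms}
Let $\eta$ be a smooth character of $L^\times$. A subscript $\eta$ denotes the generalized eigenspace. Let $I_\eta$ be the twist by $\eta^{-1}$ of the space of smooth functions on the pro-$p$ completion of $L^\times$. The group $G_L^d$ acts on it through the product map. Put
\[h^j_\eta(V)=H^j(G_L^d,V\otimes I_\eta)^{S_d}.\]

\begin{proposition}\label{prop-galois}
We have $h_\eta^j(V)=H^{j+1-d}(R\cK(V))_\eta$ for $j<d-1$, and $h^{d-1}_\eta(V)=\cK(V)^N_\eta$.
\end{proposition}
\begin{proof}
On locally finite representations, $\RG(L^\times,-\otimes I_\eta)$ is the exact functor $(-)_\eta$. A vector of $\cK(V)$ that is finite under $L^\times$ is fixed by $N$, by smoothness. By Theorem \ref{thm-local}(i) and \eqref{eq-formula}, the groups on the right are therefore $H^j(W'^d,V\otimes I_\eta\otimes\cS)^{S_d}$. By almost purity this equals $H^j(W^d,V\otimes I_\eta\otimes\cQ(C_0)^{\otimes d})^{S_d}$.

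It remains to replace each $\cQ(C_0)$ by its submodule $k$. For this we need $\RG(W,U\otimes_{\F_q}C_0/\cO_{C_0})=0$ for finite $\F_q[G_L]$-modules $U$. This complex is the base change to $k$ of the cohomology of $G_L\times\mathrm{Frob}_q^\Z$ with the same coefficients. The latter vanishes since $\mathrm{Frob}_q-1$ is bijective on $C_0/\cO_{C_0}$.
\end{proof}

\section{Global results}\label{sec-global}

\subsection{Known results}
Fix a sufficiently small $U^v$ and a sufficiently large finite field $\F\subset k$. We extend scalars from $\F$ to $k$ without comment. Let $S^D(U^v,\F)_\m$ be the localization at $\brho$ of the cohomology with infinite level at $v$. Let $(\T,\m)$ be its completed Hecke algebra, a complete noetherian local $\F$-algebra. We use the following standard facts (see \cite[\S4]{BDJ} and \cite[\S5]{Sc3}).

There is a deformation $r$ of $\brho$ over $\T$ with
\[S^D(\F)^{U^v}_\m=S^D(U^v,\F)_\m=r\otimes_\T\Pi,\qquad\pi^D(\brho)^{U^v}=\Pi[\m].\]
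Here $\Pi$ is an admissible representation of $G$, which we assume non-zero. The centre acts on it through a character $\zeta:L^\times\to\T^\times$, and $\det r|_{G_L}=\zeta^{\pm1}\omega^{-1}$. Let $Z'$ be the central subgroup of $\GL_2(\cO_L)$ that acts trivially on the tower, and let $z=\dim\cO_L^\times/Z'$. As $H^0$ and $H^2$ vanish after localization at $\m$, the Hochschild--Serre sequence shows that $\Pi$ is injective for every compact subgroup of $G/Z'$. We put
\[\rho=r|_{G_L}\otimes\omega,\qquad\rho_0=\rho/\m=\brho_v\otimes\omega,\qquad\cJ=\cJ(\Pi).\]
Tensor products of $\T$-modules are taken over $\T$.

\begin{theorem}[{\cite{So,Zh,DLLM}}]\label{thm-GK}
The representation $\Pi[\m]$ has finite length and Gelfand--Kirillov dimension at most $d$.
\end{theorem}

This combines the Casimir condition from the proof of \cite[Thm.~5.3.1]{So} with \cite[Thm.~1.1]{Zh} and the main theorem of \cite{DLLM}; see the introduction of the latter. It needs only $p>2$ and the irreducibility of $\brho$.

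Let $X$ be the limit of the diamonds of all the $X_U$ over $L$. For $x\in\Div^1(S)$, let $X_S$ be the pullback of $X/\mathrm{Frob}_q^\Z\to\Div^1$.

\begin{theorem}[{\cite[Thm.~I]{DHKZ}}]\label{thm-Igs}
There is a v-stack $\Igs$ over $\F$, with a Hecke action away from $v$ and an invariant map to the stack $\mathrm{Bun}$ of rank two bundles, with the following property. Functorially in $(S,x)$ and equivariantly, $X_S$ classifies points of $\Igs$, with bundle $\cE$, together with a map $(e_1,e_2):\cO^2\to\cE$ whose cokernel is a line bundle on $x$.
\end{theorem}

Here we have trivialized the bundles at the other places above $p$. The descent to $\Div^1$ is the Frobenius axiom of \cite[Def.~5.4]{Ki}. The direction of the modification is fixed by composing $D_v^\times\cong G$ with the inverse transpose if necessary. This does not affect our theorems.

\begin{lemma}\label{lem-depth}
The Koszul cohomology of $\Pi^\vee$ on generators of $\m$ vanishes in degrees $<2d+z$. If $\p$ is a prime of $\T$ with $\Pi/\p\Pi\ne0$, then $\dim\T/\p\ge2d+z$.
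\end{lemma}
\begin{proof}
Let $H\subset G/Z'$ be a small open pro-$p$ subgroup. It has dimension $3d+z$. The Koszul complex consists of finite free $\F[[H]]$-modules in degrees $\ge0$. By Artin--Rees over $\T[[H]]$, its cohomology modules are subquotients of sums of copies of $\Pi^\vee/\m^n$. So they have dimension $\le d$.

For a module of dimension $\le d$, the groups $\Ext^i(-,\F[[H]])$ have dimension $\le d$ and vanish for $i<2d+z$ \cite{Ve}. Thus the dual complex lies in degrees $\le0$ and has cohomology of dimension $\le d$. Dualizing again gives the first assertion. The second follows by Ischebeck's argument \cite[Thm.~17.1]{Ma}, since Nakayama's lemma holds for compact $\T$-modules.
\end{proof}

\subsection{Exchanging points}
We now use the forms over $\F$ of $R$, $\cZ$ and $\Div^n$. The $|\F|$-power Frobenius is the identity on $\Div^n$. So every presheaf of $\cO^\circ$-modules on $\Div^n$ has a semilinear automorphism $\varphi$, which commutes with all morphisms. The sheaf $\cJ$ descends to $\Div^d$, and it is a $\varphi$-sheaf in the sense of Lemma \ref{lem-phi}. We view $\rho$ as a local system on $\Div^1$. On $\tX$ it is constant, with trivial $\varphi$ since $\F$ is large.

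\begin{proposition}\label{prop-exchange}
For $S$ strictly totally disconnected, $x\in\Div^1(S)$ and $\dd\in\Div^d(S)$, there is a functorial injection of $\T\otimes A^\circ$-modules
\[\theta:\cW(x+\dd)\hookrightarrow\rho(x)\otimes\cJ(\dd),\]
whose source depends only on the divisor $x+\dd$, with the following properties.

(i) Lying in the image of $\theta$ is an open condition, which can be checked at geometric points. The map $\theta$ is bijective where $x\notin\dd$.

(ii) Fix $\dd'\in\Div^{d-1}(C)$, and let $x$ vary in $\tX_C$ with $\dd=x+\dd'$. The cokernel of $\theta$ embeds in a constant $\varphi$-sheaf $\cN\otimes_{\cO_C}\cO^\circ$. The group $W$ acts by $\zeta\omega$ on the constant sections of the image.
\end{proposition}
\begin{proof}
\emph{Step 1.} Put $\mathfrak e=x+\dd$. Let $\cY$ classify points of $\Igs$ over $S$ together with an exact sequence
\[0\to\cO\to\cE\to\cO(\mathfrak e)\otimes\Omega^{-1}\to0.\]
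The lifts to $\cE\otimes\Omega$ of the canonical section of $\cO(\mathfrak e)$ form a torsor under $H^0(\Omega)$. Pushing it out along $\psi\mapsto\psi(1)^{\pm1}$ gives an invertible $\cO^\circ$-module $\mathcal L$ on $\cY$. Define $\cW(\mathfrak e)$ as the twist by $\omega$ of $H^1_c(\cY,\mathcal L\otimes\cQ)^{U^v}_\m$.

Choose $\psi\in\cZ(S)$ with divisor $\dd$, so that $\cO(\mathfrak e)\otimes\Omega^{-1}=\cO(x)$. Let $X_\infty\subset X_S$ be the closed locus where $e_1$ vanishes at $x$, and $X'$ its complement. On $X'$ we have $\cE/\cO e_1=\cO(x)$, and $e_2$ lifts the canonical section. So $\cY=X'/N$. With the right sign above, $\mathcal L$ is given by the character $\psi^{-1}$. Hence
\[\RG_c(\cY,\mathcal L\otimes\cQ)=\varinjlim_n\RG_c(X'/N_n,\mathcal L\otimes\cQ)=\varinjlim_{\rm cores}\RG(N_n,\RG_c(X',\cQ)\otimes\psi^{-1}).\]

Write $\Theta^i=\Tor_{d-i}^{R\otimes A^\circ}(-,A^\circ)$, formed with $\psi$, and $\cA^i=H^i(X_\infty,\cQ)$. By the primitive comparison theorem \cite[Thm.~5.1]{Sc1}, $H^i(X_S,\cQ)=H^i(X_{\overline L},\F)\otimes\cQ(S)$. For $i=0$ this is $N$-trivial, so it and the terms derived from it are killed by all $\Theta^i$. We show in Step 2 that $\Theta^0(\cA^i)=0$. The long exact sequence for $X'\subset X_S$ and \eqref{eq-PD} then give an exact sequence
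\begin{equation}\label{eq-exact}
0\to\cW(x+\dd)\xrightarrow{\theta}\rho(x)\otimes\cJ(\dd)\to\omega(x)\otimes\Theta^1(\cA^0).
\end{equation}
Replacing $\psi$ by $a\psi$ changes $(e_1,e_2)$ to $(e_1,a^{-1}e_2)$. This is the action of $\mathrm{diag}(1,a)$, so $\theta$ does not depend on $\psi$. All the terms are sheaves on $\pi_0(S)$ whose stalks are their values at geometric points. This gives the first sentence of (i).

\emph{Step 2.} Choose a section $t$ of $\cO(1)$ with divisor $x$. Then $X_\infty$ is the space $\mathrm{Ig}_S$ of points of $\Igs$ with an isomorphism $\cO(1)\oplus\cO\cong\cE$; the sections $e_1,e_2$ are the images of $t,1$. This space does not depend on $x$. The group $H^0(\cO(1))$ acts on it by unipotent automorphisms, and $b\in N$ acts as $bt$, up to a sign that we absorb in the action.

The group $H^0(\cO(1))$ is the universal cover of the Lubin--Tate group $\mathbb G$. It is an open perfectoid disc, with coordinate $T$ say. The action of the disc $|T|\le|\lambda|$ on $\cA=\cA^i$ is a coaction $a\mapsto\sum_jc_{\lambda,j}(a)(T/\lambda)^j$, with finite sums. Let $|\lambda|$ tend to $1$. Since $\cA=A^{\circ\circ}\otimes\cA$, these come from a unique formal coaction $\sum_jc_j(a)T^j$. So $\cA$ is a representation of the formal group $\varinjlim_np^{-n}T_p\mathbb G$.

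The Cartier dual of $\mathbb G$ is connected of dimension $d-1$. Its universal cover is $H^0(\Omega(-1))$, and the pairing is $(t,u)\mapsto(tu)(1)$ \cite{SW}. By Cartier duality, $\cA$ is a torsion module over $B'=A^\circ[[u_1^{1/p^\infty},\dots,u_{d-1}^{1/p^\infty}]]$, and $N$ acts through the map $R\to B'$ induced by $u\mapsto tu$.

Now let $S$ be a geometric point. By Tor-independence, $\Theta^*(\cA)$ is computed by $\cA\Lo_{B'}B'/\mathfrak a$, where $B'/\mathfrak a=B'\otimes_{R\otimes\cO_C}\cO_C$ is perfect. Let $\mathbb D$ be the open polydisc with coordinates $u_j$. By \eqref{eq-cech}, $\RG_c(\mathbb D,\cQ)[-1]$ is the local cohomology complex of $B'$ tensored with $C^{\circ\circ}$. Tensoring $\cA$ with it gives $\cA$ back. So
\[\cA\Lo_{B'}B'/\mathfrak a=\cA\Lo_{B'}\RG_c(\mathbb D\cap V(\mathfrak a),\cQ)[-1],\]
and the same holds for any perfect quotient of $B'$.

The set $\mathbb D\cap V(\mathfrak a)$ is $\{u:tu=\psi\}$. If $x\notin\dd$ it is empty, and all $\Theta^j(\cA)$ vanish. Otherwise it is a single point $u$, and the complex is $\cA\Lo_{B',u}\cO_C$, which has no homology in degree $d$. This proves \eqref{eq-exact} and (i).

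\emph{Step 3.} In (ii), fix $u$ with divisor $\dd'$ and take $\psi=tu$. By Step 2, the natural map from $\Theta^1(\cA^0)$ to
\[\Tor_{d-1}^{B'}(\cA^0,A^\circ)=\cN\otimes_{\cO_C}A^\circ\]
is bijective, where $\cN$ is the same Tor group formed over $C$ at $u$. Replacing $t$ by $at$ replaces $e_2$ by $a^{-1}e_2$ and keeps $e_1$. So it rescales both summands of $\cO(1)\oplus\cO\cong\cE$ by $a^{-1}$, which is the action of the central element $a$. Thus $W$ acts on $\cN$ through the centre. Frobenius multiplies $t$ by a constant, so $\varphi$ also comes from $\cN$. Together with the twist in \eqref{eq-exact}, this is (ii).
\end{proof}

Let $U_n\subset\tX^n$ be the locus where the coordinates have distinct images in $\Div^1$. With the notation of Lemma \ref{lem-phi}, put
\[V=\cJ^\varphi(U_d),\qquad V'=\cW^\varphi(U_{d+1}).\]
These are $\m$-power torsion $\T$-modules, with actions of $W^d\rtimes S_d$ and $W^{d+1}\rtimes S_{d+1}$.

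\begin{proposition}\label{prop-generic}
On $U_d$ we have $\cJ=V\otimes\cQ$. For each coordinate of $U_{d+1}$, the map $\theta$ gives an isomorphism $V'\cong\rho\otimes V$, in which the corresponding copy of $W$ acts through $\rho$. In particular $V$ is a $\cG$-module.
\end{proposition}
\begin{proof}
Using $\theta$ to exchange one point at a time, we get an isomorphism
\[\alpha:\rho^{\otimes d}(x)\otimes\cJ(y)\cong\cJ(x)\otimes\rho^{\otimes d}(y)\]
on the locus of distinct points $(x,y)$ in $(\Div^1)^d\times_\F(\Div^1)^d$. Let $E=\F((s^{1/p^\infty}))$, and let $C'$ be its completed algebraic closure. Take $y\in U_d(C')$ with Lubin--Tate coordinates $s^{n_i}$, for distinct positive integers $n_i$ prime to $p$.

We first show that $\cJ(x)$ is generated by $\cJ(x)^\varphi$ for each $x\in U_d(C)$. As $\Pi$ is injective, $\cJ(x)$ is divisible. So it is the quotient of the Banach space $\mathfrak B=\Hom_{\cO_C}(C,\cJ(x))$ by its open unit ball. Take a map $\ell:\cQ(C')\to\cJ(y)$ and a matrix entry of $\alpha$. They give a bounded $\mathfrak B$-valued function on $\Spa C\times_\F\Spa C'$ with the diagonals removed. It is invariant under the partial Frobenius of $C$, acting on $\mathfrak B$ by $\varphi$.

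Apply a continuous $E$-linear form $C'\to E$. We obtain an invariant bounded function on the punctured disc over $C$, minus a set $\Sigma$ as in Lemma \ref{lem-remove}. By that lemma its Laurent coefficients do not depend on the circle chosen. They are therefore fixed by $\varphi$, so they have norm $0$ or $1$ and lie in $\cJ(x)^\varphi$. Since $\ell$ and the linear form were arbitrary, $\alpha$ vanishes on a circle modulo the submodule generated by $\cJ(x)^\varphi$. As $\alpha$ is surjective, this submodule is everything. By Lemma \ref{lem-phi}(a), $\cJ(x)=\cJ(x)^\varphi\otimes\cQ(C)$. This applies in particular to $x=y$.

The spaces $\tX\times_k\Spa C$ and $\Spa C'\times_k\Spa C$ are limits of punctured open discs along finite maps. They stay connected when finitely many diagonals, which consist of classical points, are removed. So Lemma \ref{lem-phi}(b) applies to $U_{d+1}\to U_d$, which gives the second assertion.

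It also applies, repeatedly, to the two projections from the complement of the diagonals in $U_d\times_k\Spa C'$. Hence $\alpha$ identifies $\rho^{\otimes d}\otimes\cJ(y)^\varphi$ with $V\otimes\rho^{\otimes d}$. The first assertion now follows from the statement at $y$.
\end{proof}

Number the coordinates $x_0,\dots,x_d$, and let $\tau$ be the transposition $(0\,1)$.

\begin{proposition}\label{prop-diag}
There is a $\T[P_1]$-linear surjection $\Pi\to\cK(V)$. To each geometric point with $x_0=x_1$ and no other coincidence is attached a $\T$-submodule $V_0'\subset V'^\tau$, such that $W$, embedded diagonally in the first two factors, acts on $V'/V_0'$ by $\zeta\omega$. If always $V_0'=V'^\tau$, the surjection is bijective.
\end{proposition}
\begin{proof}
Let $\Xi\subset\tX^{d+1}$ be the locus where only $x_0$ and $x_1$ may have the same image in $\Div^1$. On $\Xi$, the map $\theta$ for $x_0$ embeds $\cW$ in $V'\otimes\cQ$. By Lemma \ref{lem-phi}(a) and Proposition \ref{prop-exchange}(i), the image is $\mathcal U\otimes\cQ$ for a subsheaf $\mathcal U$ of the constant sheaf $V'$. So a $\varphi$-equivariant map from $\cW$ to a sum of copies of $\cQ$ is determined by its restriction to the dense open $U_{d+1}$.

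The map $\theta$ for $x_d$ identifies $\cW$ with $\rho\otimes\cJ(x_0+\dots+x_{d-1})$. Hence the isomorphism $\cJ\cong V\otimes\cQ$ extends uniquely to an embedding over $\Xi$. It is equivariant by uniqueness, and independent of $x_d$ by Lemma \ref{lem-phi}(b). It therefore descends to an embedding $\cJ\hookrightarrow\cV\otimes\cQ$ on $\cZ\smallsetminus\cZ^{(2)}$.

Let $V_0'$ be the stalk of $\mathcal U$ at a point with $x_0=x_1$. The stalk of $\rho\otimes\cV$ there is $V'^\tau$. So $V_0'\subset V'^\tau$, with equality if and only if the embedding is bijective at that point. Now let $x_0=x_1$ vary, keeping the other coordinates fixed. By Lemma \ref{lem-phi}(b), elements of $V'$ map to constant sections of the sheaf in Proposition \ref{prop-exchange}(ii). This gives the action on $V'/V_0'$.

Finally $\Pi=H^{d-1}(\cZ,\cJ)$ by \eqref{eq-inv}. By Lemma \ref{lem-dim}, $H^{d-1}$ is unchanged when a sheaf is replaced by its extension by zero from $\cZ\smallsetminus\cZ^{(2)}$, and it vanishes for sheaves supported on $\cZ^{(1)}$. The remaining assertions follow.
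\end{proof}

\subsection{The Kirillov model}

\begin{theorem}\label{thm-model}
There is a $\T$-module $M$, whose dual is finitely generated of depth at least $2d+z$, such that $\Pi\cong\cK(\rho^{\otimes d}\otimes M)$ as $\T[P_1]$-modules. Here $\cG$ acts trivially on $M$. Moreover $\det\rho=\zeta\omega$ on $M$.
\end{theorem}
\begin{proof}
\emph{Step 1.} Let $\n\subset\T$ be generated by the values of $\mathrm{tr}\,\rho-\mathrm{tr}\,\rho_0$. We show that $V[\n]$ is finite-dimensional. Modulo $\n$, each element of the kernel of $\F[G_L]\to\End(\rho_0^{\rm ss})$ has square zero in $\End(\rho)$, by Cayley--Hamilton. As $p$ is odd, the cube of this kernel acts as zero. Since $p>d$, the $\cG$-module $V[\n]$ has a finite filtration with semisimple quotients.

The centre of $G$ acts on $V[\n]$ by a character. For a submodule $V_a\subset V[\n]$, let $\Pi_a\subset\Pi$ be the saturated preimage of the image of $\cK(V_a)$. It is $G$-stable by Lemma \ref{lem-PG} and Theorem \ref{thm-GK}. If $V[\n]/V_a$ contained an infinite direct sum, then by Theorem \ref{thm-local} the admissible representation $\Pi/\Pi_a$ would contain an infinite direct sum of non-zero subrepresentations. This is impossible. So $V[\n]$ is finite-dimensional, and $V^\vee$ is finitely generated over $\T$.

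\emph{Step 2.} Let $\p$ be an associated prime of $V^\vee$. We show that $\rho$ is absolutely irreducible at $\p$. The representation $\Pi/\p\Pi$ surjects onto $\cK(V/\p V)\ne0$. So $\dim\T/\p\ge2d+z$ by Lemma \ref{lem-depth}.

Suppose that $\mathrm{tr}\,\rho=\chi+\chi'$ over a domain finite over $\T/\p$. By Step 1, $\p+\n$ is $\m$-primary. Hence this domain is finite over the closed subring generated by the values of $\chi$ and $\zeta$. That subring has dimension at most $(d+1)+z<2d+z$, a contradiction.

\emph{Step 3.} By Step 2 and prime avoidance, there is a $c\in\T$ that acts surjectively on $V$ and such that $c\,\End(\rho)$ lies in the image of $\T[W]$. Proposition \ref{prop-generic} gives $d+1$ actions of $\End(\rho)$ on $V'$. The commutators between different ones are killed by $c^2$, so they vanish. Therefore
\[V'=\rho^{\otimes(d+1)}\otimes M,\qquad V=\rho^{\otimes d}\otimes M\]
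for a $\T[S_{d+1}]$-module $M$.

Let $M^\pm$ be the eigenspaces of $\tau$ on $M$. By Proposition \ref{prop-diag}, $W$ acts by $\zeta\omega$ on $V'/V'^\tau$, and hence on
\[(\wedge^2\rho\otimes M^+)\oplus(\Sym^2\rho\otimes M^-).\]
But $\Sym^2\rho$ is not scalar at any associated prime of $M^\vee$. So $M^-=0$, the group $S_{d+1}$ acts trivially on $M$, and $\det\rho=\zeta\omega$ on $M$.

The projection $V'\to V'/V_0'$ now amounts to a $W$-equivariant map $\rho\otimes M_1\to\rho\otimes M_2$, where $W$ acts trivially on the $M_i$ and $c$ is surjective on $M_1$. Such a map is $\End(\rho)$-linear. So the projection factors through $\wedge^2\rho\otimes M_1$, and $V_0'=V'^\tau$. Thus $\Pi\cong\cK(V)$.

Finally, the functor $M'\mapsto\cK(\rho^{\otimes d}\otimes M')$ is exact and faithful up to $\approx$. So the vanishing in Lemma \ref{lem-depth} passes from $\Pi^\vee$ to $M^\vee$.
\end{proof}

\subsection{Application}

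\begin{proof}[Proof of Theorem \ref{thm-lattice}]
Put $m=\dim M[\m]$. Theorems \ref{thm-model} and \ref{thm-local}(i) give $\pi\approx\cK(\rho_0^{\otimes d})^{\oplus m}$. As $\pi$ has a central character, Lemma \ref{lem-PG} shows that its saturated subrepresentations are the same for $P_1$ and for $G$. Now apply Theorem \ref{thm-local}(ii).

By the results of Pa\v{s}k\=unas, an infinite-dimensional irreducible representation with given central character is determined by its $P_1$-socle. It is non-supersingular if and only if this socle is a twist of $C_c^\infty(N)$. The last assertions therefore follow from Theorem \ref{thm-local} and \eqref{eq-PS}.
\end{proof}

From now on we are in the situation of Theorem \ref{thm-char}. Since $d<p$, we have $\omega=1$ only for $L\cong\Q_p(\mu_p)$. A constituent $\eta\circ\det$ of $\Pi$ satisfies $\eta^2=\zeta\bmod\m$. Fix such an $\eta$, so that $\det(\rho_0\eta^{-1})=\omega$.

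Let $\Lambda$ be the Iwasawa algebra over $\F$ of the pro-$p$ completion of $L^\times$, and let $\tilde\eta$ be the universal deformation of $\eta$ over $\Lambda$. Put $\T'=\T\widehat\otimes\Lambda$. Let $Q^\bullet=[Q^0\to Q^1\to Q^2]$ be the minimal complex of finite free $\T'$-modules representing $\RG(G_L,\rho\otimes\tilde\eta^{-1})$. For a torsion $\T$-module $M'$, the K\"unneth formula gives
\begin{equation}\label{eq-kunneth}
h^j(M'):=h^j_\eta(\rho^{\otimes d}\otimes M')=H^j\bigl(\Sym^dQ^\bullet\otimes_{\T'}(M'\otimes_\F\Lambda^\vee)\bigr),
\end{equation}
where $\Sym^d$ is the graded symmetric power. By Tate duality, $Q^0$ and $Q^2$ have the same rank. There are two cases.

\emph{Case A: $\eta$ does not embed in $\rho_0$.} Then $Q^\bullet$ lies in degree $1$, and $h^j(M')=0$ for all $j<d$.

\emph{Case B: $\eta$ embeds in $\rho_0$.} Then $\rho_0^{\rm ss}=\eta\oplus\eta\omega$, so $\omega\ne1$ and $\Lambda\cong\F[[z_0,\dots,z_d]]$. The ranks of $Q^\bullet$ are $1$, $2d+2$, $1$. Write its differentials as $f\in Q^1$ and $f':Q^1\to\T'$. Consider the complex
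\[K^\bullet=\wedge^\bullet Q^1\otimes_{\T'}\T'[y],\qquad\deg y=2,\qquad\partial=f\wedge{}+y\,\iota_{f'}.\]
Using divided powers of a generator of $Q^0$, we identify $\Sym^dQ^\bullet$ with the quotient of $K^\bullet$ by the terms $\wedge^nQ^1\cdot y^h$ with $n+h>d$. Put $\mathsf H^j(M')=H^j(K^\bullet\otimes_{\T'}(M'\otimes_\F\Lambda^\vee))$. Then $\mathsf H^j(M')=h^j(M')$ for $j<d$.

\begin{lemma}\label{lem-B}
In Case B the following hold.

(a) $\sum_j\dim\mathsf H^j(\F)X^j=(1+X)^{d+1}/(1-X^2)$.

(b) $\mathsf H^j(M)=0$ for all $j>0$.
\end{lemma}
\begin{proof}
(a) Since $\omega\neq1$, the space $H^0(G_L,\rho_0\otimes I_\eta)$ is a line. So modulo $\m$ we may write $f=(z_0,\dots,z_d,0,\dots,0)$. Consider the subcomplex generated by the socle of $\Lambda^\vee$, the last $d+1$ basis vectors and $y$. Its differential is zero. Its inclusion is a quasi-isomorphism, as one sees on the graded pieces for the powers of $y$.

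(b) Let $\mathsf M=M^\vee\widehat\otimes\Lambda$, which has depth at least $3d+1+z$. Let $E_j=\mathsf H^j(M)^\vee$, and let $H_j$ be the Koszul homology of $\mathsf M$ on the $2d+2$ coordinates of $f$. Multiplication by $y$ gives a long exact sequence
\[\cdots\to H_j\to E_j\to E_{j-2}\to H_{j-1}\to\cdots.\]
By Proposition \ref{prop-galois} and \eqref{eq-inv}, $E_0=\mathsf M/(f)$ is dual to $\Tor_d^R(\Pi,k)_\eta$. By \eqref{eq-PD}, this is a twist of a direct summand of the ordinary part of $\Pi$. The ordinary part is admissible, and is a direct summand of $\Pi^{N_0}$ \cite{Em}. So $E_0$ is finite free over the Iwasawa algebra of an open subgroup of the diagonal torus modulo $Z'$. In particular it is Cohen--Macaulay of dimension $d+z$.

The grade of $(f)$ on $\mathsf M$ is therefore at least $2d+1$. Hence $H_j=0$ for $j\ge2$. Also $H_1$ embeds in the quotient of $\mathsf M$ by a regular sequence of length $2d+1$, so its non-zero submodules have dimension at least $d+z$ \cite[\S\S1.2, 1.6]{BH}. We get $y:E_{j+2}\cong E_j$ for $j\ge1$, and an exact sequence
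\[0\to E_2\to E_0\to H_1\to E_1\to0.\]

For $e\in Q^1$, the operator $e\wedge$ is a null-homotopy of $f'(e)y$. So $E_1$ and $E_2$ are supported where $f=f'=0$. At such a prime, $\rho$ has $\tilde\eta$ as a subrepresentation and $\tilde\eta\omega$ as a quotient. As $\omega\ne1$, this forces $\tilde\eta^2=\zeta$. Since $E_0$ is finite over the Iwasawa algebra of the torus, $E_1$ and $E_2$ have dimension at most $z$.

As $E_0$ is Cohen--Macaulay, $E_2=0$. As $d\ge2$, we have $\Ext^1_{\T'}(E_1,E_0)=0$ \cite[Thm.~17.1]{Ma}. So $E_1$ embeds in $H_1$, and $E_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-char}]
In both cases $h^{d-1}(M)=0$. By Proposition \ref{prop-galois}, $\Pi$ contains no character, so $\Pi^N=0$.

For a subspace $M'\subset M[\m]$, put $V_1=\rho_0^{\otimes d}\otimes M'$. Let $\pi(M')\subset\Pi$ be the saturation of the image of $\cK(V_1)$. It is $G$-stable, and it is killed by $\m$ because $\Pi^N=0$. We have $\pi(M[\m])=\pi$, and an exact sequence
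\[0\to\cK(V_1)/\cK(V_1)^N\to\pi(M')\to\cK(V/V_1)^N\to0.\]

We count the occurrences of $\eta$ in this $P_1$-representation. An irreducible principal series with central character $\eta^2$ does not have $\eta$ as a $P_1$-constituent. So this count is the multiplicity of $\eta\circ\det$.

For a subquotient $V_2$ of $V_1$, let $\ell(V_2)$ be the multiplicity of $\eta$ in $\cK(V_2)/\cK(V_2)^N$, and put
\[e(V_2)=\sum_{j<d}(-1)^{d-1-j}\dim h^j_\eta(V_2).\]
By Proposition \ref{prop-galois}, $\ell+e$ is the multiplicity of $\eta$ in the Euler characteristic of $R\cK$. So it is additive. For simple $V_2$ the representation $\cK(V_2)/\cK(V_2)^N$ is irreducible, by Theorem \ref{thm-local}(ii) and the absence of $N$-trivial quotients. Thus $\ell(V_2)=0$. The multiplicity we seek is therefore
\begin{equation}\label{eq-count}
e(V_1^{\rm ss})-e(V_1)+\dim h^{d-1}(M/M').
\end{equation}
Here $V_1^{\rm ss}=(\rho_0^{\rm ss})^{\otimes d}\otimes M'$, since $p>d$. Formula \eqref{eq-kunneth} and Lemma \ref{lem-B}(a) are local, and apply to $\rho_0^{\rm ss}$ as well. In particular all the numbers above are finite. Put $n=\dim M'$.

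If $\eta$ does not occur in $\rho_0^{\rm ss}$, all three terms of \eqref{eq-count} vanish.

If $\eta$ occurs in $\rho_0^{\rm ss}$ but does not embed in $\rho_0$, only the first term remains. It is $n$ times the coefficient of $X^{d-1}$ in $(1+X)^d/(1-X^2)$, that is, $2^{d-1}n$.

If $\eta$ embeds in $\rho_0$, the first two terms cancel. By Lemma \ref{lem-B}(b) we have $h^{d-1}(M/M')\cong\mathsf H^d(M')$. This has dimension $n\sum_h\binom{d+1}{d-2h}=2^dn$.

These are the stated multiplicities, with $\chi=\eta\omega^{-1}$. So the length of $\pi(M')$ is proportional to $\dim M'$. Let $(b_i)$ be a basis of $M[\m]$. The sum of the $\pi(\F b_i)$ is direct since $\Pi^N=0$, and it equals $\pi$ by comparing lengths. For the same reasons, $\pi(\F(b_i+b_j))$ is the graph of an isomorphism $\pi(\F b_i)\cong\pi(\F b_j)$. Call this representation $\pi_v$.

When $U^v$ shrinks, $M[\m]$ embeds in its analogue, because the construction is functorial. The representation $\pi(\F b_i)$ does not change, since its length does not. Passing to the limit completes the proof.
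\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Suppose $\chi_1\ne\chi_2$. The image of $k[G_L]$ in $\End(\brho_v)$ is the upper triangular algebra. So $\brho_v^{\otimes d}$ is uniserial, with simple layers of dimension $\binom di$ for $0\le i\le d$.

Suppose $\chi_1=\chi_2$. Up to twist, $\brho_v^{\otimes d}=k[\epsilon_1,\dots,\epsilon_d]/(\epsilon_i^2)$, and its submodules are the $S_d$-stable ideals. Its socle is a line. The next layer is the sum of the trivial and the standard representation of $S_d$. By Schur--Weyl duality, the Specht module of $(d-j,j)$ occurs $d-2j+1$ times in all, and $\sum_{1\le j\le d/2}(d-2j+1)=\lfloor d^2/4\rfloor$.

The central character of $\pi_v$ is $\chi_1\chi_2\omega$. By \eqref{eq-PS}, the constituent attached to $\chi_i^{\otimes d}$ is special if and only if $\chi_i=\chi_{3-i}\omega$. With Theorems \ref{thm-lattice} and \ref{thm-char}, this gives the table and the uniseriality. It also shows that the socle $\pi_0$ of $\pi_v$ is irreducible, and that it is special exactly when $\chi_1\chi_2^{-1}=\omega$.

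Assume $\chi_1\chi_2^{-1}\ne\omega$. There is a unique submodule $V_2\subset\rho_0^{\otimes d}$ of length two whose top corresponds to a supersingular representation. Let $\kappa$ be the image of $\cK(V_2)$ in $\pi_v/\pi_0$. The previous proof gives $\ell(\rho_0^{\otimes d})=0$ for every $\eta$, so $\kappa^N=0$. Also $\kappa$ has no non-zero $N$-trivial quotient. Hence $\kappa$ is irreducible and is the restriction of a supersingular representation, so it is $G$-stable. Its preimage in $\pi_v$ is the required subrepresentation. It is unique because $V_2$ is.
\end{proof}

\section{Appendix}

We prove the analytic lemmas used above. Write $[\lambda]$ for the Lubin--Tate action in characteristic $p$.

\begin{lemma}\label{lem-cap}
Let $P_n(X,t)=\prod_\lambda(X-[\lambda]t)$, where $\lambda$ runs over representatives of $(\cO_L/\varpi^n)^\times$. If $t\in C^{\circ\circ}$ and $X\in[\cO_L^\times]t$, then $\mathrm{val}\,P_n(X,t)\ge(n-1)\,\mathrm{val}(t)\deg P_n$.
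\end{lemma}
\begin{proof}
For $1\le i<n$, exactly $(q-1)q^{n-1-i}$ factors have valuation $q^i\mathrm{val}(t)$.
\end{proof}

\begin{lemma}\label{lem-remove}
In the punctured open perfectoid disc over $C$, let $\Sigma$ be a finite union of sets $\{s:s^a\in[L^\times]t\}$, with $a\geq1$ and $0\ne t\in C^{\circ\circ}$. A bounded Banach-valued function on the complement of $\Sigma$ has the same Laurent expansion on all circles $|s|=r$ that miss $\Sigma$.
\end{lemma}
\begin{proof}
The values lie in a space of countable type. Applying linear forms, we reduce to a scalar function $h$ with $|h|\le1$. Let $\Sigma_0$ be the compact part of $\Sigma$ between two such circles. The Mittag-Leffler decomposition does not increase norms and commutes with Frobenius, so it passes to completed perfections. It gives $h=h_0+h_1$. Here $h_0$ is defined on the whole annulus, and $h_1$ is a function on $\mathbb P^1\smallsetminus\Sigma_0$ that is bounded by $1$ and vanishes at $\infty$. We show $h_1=0$.

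Let $c>0$. By Lemma \ref{lem-cap} there is a monic polynomial $\Phi$, of degree $n$ say, with roots in the open unit disc and $|\Phi|<e^{-cn}$ on $\Sigma_0$. The norm of $h_1$ along $\Phi$ is a function bounded by $1$ on $\{|u|\ge e^{-cn}\}$. For $r\ge1$, its Gauss norm at radius $r^n$ is $\|h_1\|_r^n$. Logarithmic convexity gives $\|h_1\|_1\le\|h_1\|_e^{c/(c+1)}$. Letting $c$ grow, we get $\|h_1\|_1\le\|h_1\|_e$. On $|s|\geq1$ the series $h_1$ involves only negative powers of $s$, so $h_1=0$.
\end{proof}

A \emph{$\varphi$-sheaf} on a space over $\F$ is a v-sheaf $\cF=\cO^{\circ\circ}\otimes\cF$ of torsion $\cO^\circ$-modules, with a bijection $\varphi$ that is semilinear for the $|\F|$-power map. We require that sections be determined by their values at geometric points, and that $\cF(S)=\cF(C)\otimes_{\cO_C}A^\circ$ for affinoids $S$ over a geometric point. Put $\cF^\varphi=\mathcal Hom_\varphi(\cQ,\cF)$.

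\begin{lemma}\label{lem-phi}
(a) Let $V$ be an $\F$-vector space. Every submodule $\mathcal M=C^{\circ\circ}\mathcal M$ of $V\otimes\cQ(C)$ with $\varphi(\mathcal M)=\mathcal M$ has the form $V_1\otimes\cQ(C)$. In particular $\cF^\varphi\otimes\cQ\to\cF$ is injective at geometric points.

(b) If $S'\to S$ is a v-cover with connected geometric fibres, then $\cF^\varphi(S)=\cF^\varphi(S')$.
\end{lemma}
\begin{proof}
(a) It suffices to show that a non-zero $\mathcal M$ contains some $u\otimes\cQ(C)$ with $u\ne0$. We may take $V$ finite-dimensional. The preimage of $\mathcal M$ in $V\otimes C$ contains an element of norm $>1$. Being $\varph$-stable it is unbounded, so it contains a line. Its largest $C$-subspace is $\varphi$-stable, hence defined over $\F$.

(b) By descent, we need to show that a section $u$ takes the same value at any two $C$-points of a connected fibre. After subtracting a constant section, it suffices to show that the vanishing locus of $u$ is open and closed.

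For $w\in\cF(C)\otimes A^\circ$, the valuation of the annihilator of $w(z)$ is a continuous function of the rank one point $z$. Indeed, by flatness we may replace $\cF(C)$ by a finitely generated submodule, and such a module is a direct sum of cyclic ones up to an arbitrarily small error. Take $w=u(\lambda^{-1})$ with $0<|\lambda|<1$. By (a), $u$ is zero or injective at each point. So the function takes only the values $0$ and $\mathrm{val}(\lambda)$.
\end{proof}

\begin{lemma}\label{lem-corona}
Let $B=k[[s_1^{1/p^\infty},\dots,s_d^{1/p^\infty}]]$. Let $b,f_1,\dots,f_d$ lie in its maximal ideal, with $|b|\le\max_j|f_j|$ at the rank one points of $X_B$. Then $b^{4d+4}\in(f_1,\dots,f_d)$.
\end{lemma}
\begin{proof}
Let $f^{(r)}=(f_1,\dots,f_d,s_1^r,\dots,s_d^r)$. Locally on $X_B$, one member of this sequence divides $b$ in $\cO^\circ$. So $b$ kills the homology sheaves of $\Kos(f^{(r)};\cQ)$, and $b^{2d+1}$ kills its hypercohomology. By \eqref{eq-cech}, $b^{2d+2}$ kills the homology of $\Kos(f^{(r)};\cC)=\Kos(f^{(r)};B)[d]$. Since $B$ is complete, $\Kos(f;B)=R\varprojlim_r\Kos(f^{(r)};B)$. Hence $b^{4d+4}$ kills $B/(f)$.
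\end{proof}

\end{document}
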